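\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\GG}{\mathcal G}
\newcommand{\TT}{\mathcal T}
\newcommand{\Sep}{\mathcal S}
\newcommand{\Alg}{\mathcal A}
\newcommand{\MMM}{\mathscr M}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}

\begin{document}

\title{A Riemann hypothesis for Selberg zeta functions\\ weighted by geodesic currents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The two-variable Selberg zeta function of the Farey map weights each closed geodesic of the modular surface by its number of crossings with the imaginary axis. We replace the modular surface by any hyperbolic surface of finite area, and the imaginary axis by any geodesic current, and prove that the resulting zeta function has no non-real zeros to the right of the critical line. On closed surfaces this gives smoothed prime geodesic theorems with square-root error, for weights such as the length in a second negatively curved metric and for all moments of intersection numbers. We also identify the functions $u_w$ of Bonanno and Isola, for $|w|<1$, with the resonant states of a transmission problem on the ideal triangle.
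\end{abstract}

\section{Introduction}

Let $\Gamma$ be a lattice in $G=\mathrm{PSL}(2,\R)$, acting on the upper half-plane $\HH$. The Selberg zeta function of $\Gamma$ is a product over closed geodesics, and its zeros with $\Re(q)>\frac12$ are real. The reason is that at such a zero $q(1-q)$ is an eigenvalue of the self-adjoint operator $\Delta=-y^2(\partial_x^2+\partial_y^2)$ on $\Gamma\backslash\HH$ (see \cite{Iw}).

For the modular group, Mayer \cite{Ma} wrote this function as a Fredholm determinant of transfer operators, and Lewis and Zagier \cite{LZ} matched the eigenfunctions with Maass forms. Transfer operators can carry further weights. Starting from the Farey map, Bonanno and Isola \cite{BI1} introduced
\[
(\LL_{q,w}h)(z)=\sum_{n\ge1}\frac{w^n}{(z+n)^{2q}}\,h\Big(\frac1{z+n}\Big),\qquad
Z(q,w)=\det(1-\LL_{q,w})\det(1+\LL_{q,w}).
\]
In the Euler product of $Z(q,w)$, a closed geodesic which crosses $n$ edges of the Farey tessellation in one period has the weight $w^n$. For $0<w<1$ this weight is not a character of the group, so Selberg's argument does not apply as it stands. In \cite{BI2} the same authors attach a function $u_w$ on the imaginary axis to each even zero of $Z(q,w)$, and ask whether these functions have a place in spectral theory.

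We show that the reality of the zeros survives for every weight of this kind, on every surface. A \emph{geodesic current} is a $\Gamma$-invariant, locally finite, positive Borel measure $\mu$ on the space of unoriented geodesics of $\HH$. Let $\gamma\in\Gamma$ be hyperbolic, with translation length $\ell(\gamma)$, and let $p$ be a point of its axis. The \emph{intersection number} $i(\gamma,\mu)$ is the measure of the set of geodesics which cross $[p,\gamma p)$ transversally. We define
\[
Z_\mu(q):=\prod_{\{\gamma\}\ \mathrm{primitive}}\ \prod_{k\ge0}\Big(1-e^{-(q+k)\ell(\gamma)-i(\gamma,\mu)}\Big),\qquad \Re(q)>1,
\]
where $\{\gamma\}$ denotes a hyperbolic conjugacy class. For $0<w\le 1$, the function $Z(q,w)$ is the case in which $\mu$ gives mass $\log(1/w)$ to each Farey edge. On a closed surface, $i(\gamma,\mu)$ can be any positive multiple of
\begin{itemize}
\item the geometric intersection number of $\gamma$ with a fixed closed curve;
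\item the length of $\gamma$ in a second hyperbolic, or negatively curved, metric \cite{Bo,Ot};
\item the logarithm of the ratio of the extreme eigenvalues of $\gamma$ in a Hitchin representation \cite{MZ}.
\end{itemize}
Our main result, proved in Sections \ref{sec-sectors} to \ref{sec-closed}, is the following.

\begin{thma}
Let $\Gamma$ be a lattice in $\mathrm{PSL}(2,\R)$ and let $\mu$ be a geodesic current.
\begin{enumerate}[(i)]
\item $Z_\mu$ extends to a holomorphic function without zeros on $\Omega:=\{\Re(q)>\frac12\}\setminus(\frac12,1]$.
\item If $\Gamma\backslash\HH$ is a closed surface, then $Z_\mu$ extends holomorphically to $\Re(q)>0$. Its zeros with $\Re(q)>\frac12$ are real and finite in number.
\end{enumerate}
\end{thma}

\noindent
No regularity or smallness of $\mu$ is assumed. The case $\mu=0$ on a closed surface shows that $\frac12$ cannot be lowered. The statement has to be one-sided: if $i(\gamma,\mu)=t\,\ell(\gamma)$, then $Z_\mu(q)=Z_0(q+t)$, so zeros do move to the left of the line. Taking $t<0$ shows that the theorem fails for signed measures.

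In Section \ref{sec-closed} we deduce counting results. Here $\MMM[\Phi](q)=\int_0^\infty\Phi(u)u^{q-1}du$ is the Mellin transform.

\begin{thmb}
Let $\Gamma\backslash\HH$ be a closed surface, $\mu$ a geodesic current, $\Phi\in C_c^\infty(0,\infty)$ and $\eps>0$. As $x\to\infty$,
\begin{equation}\label{B1}
\sum_{\{\gamma\}\ \mathrm{primitive}}\ell(\gamma)\,e^{-i(\gamma,\mu)}\,\Phi\big(e^{\ell(\gamma)}/x\big)=\sum_j\MMM[\Phi](q_j)\,x^{q_j}+O\big(x^{\frac12+\eps}\big),
\end{equation}
where the $q_j$ are the zeros of $Z_\mu$ in $(\frac12,1]$, with multiplicity. Moreover, for every integer $k\ge1$ there are polynomials $P_{j,k}$ such that
\begin{equation}\label{B2}
\sum_{\{\gamma\}\ \mathrm{primitive}}\ell(\gamma)\,i(\gamma,\mu)^k\,\Phi\big(e^{\ell(\gamma)}/x\big)=\sum_j x^{s_j}P_{j,k}(\log x)+O\big(x^{\frac12+\eps}\big),
\end{equation}
where the $s_j\in(\frac12,1]$ are the numbers for which $s_j(1-s_j)$ is an eigenvalue of $\Delta$.
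\end{thmb}

In Section \ref{sec-farey} we return to the functions $u_w$. Let $\TT$ be the ideal triangle with vertices $-1,0,\infty$, and put $\zeta=\frac{z-i}{z+i}$ and $\varrho=1-|\zeta|^2$. We call a function $U$ on $\HH$ \emph{outgoing} if $\varrho^{-q}U$ is a Lipschitz function of $\zeta$, and \emph{symmetric} if it is invariant under the six isometries of $\TT$.

\begin{thmc}
Let $\Re(q)>0$ and $0<|w|<1$. Put $a=1$ on $\TT$ and $a=\frac{1-w}{1+w}$ on $\HH\setminus\TT$. The functions $u_w$ of \cite{BI2} are exactly the restrictions to the imaginary axis of the symmetric outgoing weak solutions of
\begin{equation}\label{transm}
-y^2\,\mathrm{div}(a\nabla U)=q(1-q)\,a\,U .
\end{equation}
\end{thmc}

\noindent
For real $w$ this is a self-adjoint problem, and the $u_w$ are the traces of its symmetric resonant states. We do not treat $|w|\ge1$.

We now compare Theorem A with earlier work. For finite-dimensional unitary twists the reality of the zeros is classical; non-unitary twists are surveyed in \cite{Poh}. For H\"older weights on a closed surface, the method of Dolgopyat \cite{Do}, applied to zeta functions in \cite{PS}, gives a zero-free strip of small, unspecified width next to the leading zero. Series which are linear in a smooth observable are studied in \cite{AZ}, and closed geodesics with fixed intersection numbers are counted in \cite{Ch}. We know of no earlier result which excludes all non-real zeros in $\Re(q)>\frac12$ for general currents, or for the three families listed above.

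The proof starts from a known fact: the exponential of minus the measure of the geodesics separating $o$ from $\gamma o$ is a positive definite function of $\gamma$. This goes back to Haagerup \cite{Ha} for free groups; see \cite{CMV} for spaces with measured walls. It provides an infinite-dimensional unitary representation, whose Casimir operator takes the place of $\Delta$. This representation has no character, so we cannot use a trace formula. We work instead with sums over sectors, which were studied by Good \cite{Go} for the trivial weight. We treat them by the thickening argument of Margulis \cite{Mar} and a form of Ratner's differential equation \cite{Ra}. Two facts then lead back to closed geodesics. The weight $e^{-i(\gamma,\mu)}$ differs from a matrix coefficient by a superposition of indicator functions of sectors, and these indicator functions are just regular enough to reach the critical line.

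\section{Notations for directions and boxes}\label{sec-not}

We write $\sigma=\Re(q)$, and for $0<\eps<\frac14$ we put
\[
\Pi_\eps:=\{q:\ \tfrac12+\eps\le\sigma\le3,\ |\Im(q)|\ge\eps\}.
\]
The symbol $\doteq$ means equality up to a non-zero factor depending only on $q$.

Call a point of $\HH$ \emph{regular} if the geodesics through it form a $\mu$-null set. By Fubini's theorem almost every point is regular. We fix a regular point $o$ with trivial stabilizer in $\Gamma$, and conjugate so that $o=i$. The visual angle at $o$ identifies the circle $\partial\HH$ with $[0,2\pi)$, and $B(\xi,r)$ is the closed arc with centre $\xi$ and radius $r$.

For $\gamma\ne1$ let $d_\gamma=d(o,\gamma o)$, and let $\vt^\pm_\gamma\in\partial\HH$ be the direction of $\gamma^{\pm1}o$ seen from $o$. The series $\sum e^{-\sigma d_\gamma}$ converges for $\sigma>1$. The attracting and repelling fixed points of a hyperbolic $\gamma$ are $\gamma_+$ and $\gamma_-$. For a finite positive measure $\nu$ on $\partial\HH$ we put
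\[
\nu[\gamma]:=\nu\big(B(\vt_\gamma^+,Ce^{-d_\gamma})\big)+\nu\big(B(\vt_\gamma^-,Ce^{-d_\gamma})\big),
\]
where $C$ is a sufficiently large constant. The following lemma controls our error terms.

\begin{lemma}\label{lem-shadow}
We have $\sum_{\gamma\ne1}e^{-d_\gamma/2}\big(e^{-d_\gamma}+\nu[\gamma]\big)\ll_C 1+\nu(\partial\HH)$.
\end{lemma}

\begin{proof}
Fix $\xi\in\partial\HH$ and $n\ge0$. If $n\le d_\gamma<n+1$ and $\xi\in B(\vt_\gamma^\pm,Ce^{-d_\gamma})$, then $\gamma^{\pm1}o$ is at bounded distance from the point of the ray $[o,\xi)$ at distance $n$ from $o$. The orbit $\Gamma o$ is uniformly discrete, so there are $O_C(1)$ such $\gamma$. Integrate over $\xi$ and sum over $n$.
\end{proof}

Let $\Alg$ be the space of functions on $\partial\HH\times\partial\HH$ which can be written, at every point, as
\begin{equation}\label{boxes}
W(\xi,\eta)=\int \mathbf 1_I(\xi)\,\mathbf 1_J(\eta)\,d\tau(I,J).
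\end{equation}
Here $\tau$ is a finite complex measure on pairs of subintervals of $[0,2\pi)$, which may be open, closed or half-open. Let $\|W\|$ be the infimum of the total variations of such $\tau$. An intersection of intervals is an interval, and measures with summable norms can be added, so $\Alg$ is a Banach algebra. For smooth $W$, the fundamental theorem of calculus in each variable gives
\begin{equation}\label{smooth-norm}
\|W\|\le\sup|W|+\sup_\eta\int|\partial_\xi W|\,d\xi+\sup_\xi\int|\partial_\eta W|\,d\eta+\iint|\partial_\xi\partial_\eta W|\,d\xi\,d\eta .
\end{equation}
The right hand side does not depend on the parametrization of the circle.

Given $W\in\Alg$, take a nearly optimal $\tau$, and let $\nu_W$ be the sum of the images of $|\tau|$ under the four endpoint maps. Then $\nu_W(\partial\HH)\le5\|W\|$ and
\begin{equation}\label{osc}
|W(\xi,\eta)-W(\xi',\eta')|\le\nu_W(B(\xi,r))+\nu_W(B(\eta,r))\qquad\text{for }\xi'\in B(\xi,r),\ \eta'\in B(\eta,r).
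\end{equation}

\section{From positive definite functions to sums over sectors}\label{sec-sectors}

\subsection{The Laplace transform of a matrix coefficient}

Let
\[
X=\begin{pmatrix}\frac12&0\\0&-\frac12\end{pmatrix},\quad
N_+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad
N_-=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad
\omega=\begin{pmatrix}0&-1\\1&0\end{pmatrix},
\]
and put $a_t=\exp(tX)$, $n_\pm(x)=\exp(xN_\pm)$ and $K=\mathrm{PSO}(2)$. Let $\pi$ be a unitary representation of $G$. The Casimir operator $\mathcal C=-(X^2+X+N_-N_+)$ is essentially self-adjoint on the smooth vectors \cite{NS}. Hence the resolvent $\mathcal R_q=(\mathcal C-q(1-q))^{-1}$ is holomorphic for non-real $q$ with $\sigma>\frac12$, and
\[
\|\mathcal R_q\|\le\big((2\sigma-1)\,|\Im(q)|\big)^{-1}.
\]
It commutes with $\pi(G)$, so it preserves smooth vectors and commutes with $X$ and $N_\pm$.

\begin{lemma}\label{lem-laplace}
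For smooth vectors $v_1,v_2$, the function
\[
L(q;v_1,v_2):=\int_0^\infty e^{(1-q)t}\langle\pi(a_t)v_1,v_2\rangle\,dt,\qquad\sigma>1,
\]
extends holomorphically to $\Omega$. For $q\in\Pi_\eps$ and every $M\ge1$,
\[
L(q;v_1,v_2)\ll_\eps M^{\frac12-\eps}\big(|q|\,\|v_1\|+\|Xv_1\|\big)\|v_2\|+M^{-\frac12-\eps}\,\|N_+v_1\|\,\|N_-v_2\| .
\]
\end{lemma}

\begin{proof}
Let $v$ be smooth and $f(t)=\langle\pi(a_t)v,v_2\rangle$. Since $N_+\pi(a_t)=e^{-t}\pi(a_t)N_+$ and $N_-$ is skew-symmetric,
\[
\langle\pi(a_t)\mathcal Cv,v_2\rangle=-f''(t)-f'(t)+e^{-t}\langle\pi(a_t)N_+v,N_-v_2\rangle .
\]
Let $\sigma>1$, $q\notin\R$ and $T=\log M$. Multiply by $e^{(1-q)t}$, integrate by parts on $[T,\infty)$, and take $v=\mathcal R_qv_1$. This gives
\[
\begin{aligned}
L(q;v_1,v_2)={}&\int_0^Te^{(1-q)t}\langle\pi(a_t)v_1,v_2\rangle\,dt+e^{(1-q)T}\langle\pi(a_T)\mathcal R_q(X+q)v_1,v_2\rangle\\
&+\int_T^\infty e^{-qt}\langle\pi(a_t)\mathcal R_qN_+v_1,N_-v_2\rangle\,dt .
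\end{aligned}
\]
The right hand side is holomorphic for non-real $q$ with $\sigma>\frac12$. The bound follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Sums over sectors}

\begin{proposition}\label{prop-sector}
Let $\phi$ be a positive definite function on $\Gamma$ with $\phi(1)=1$, and let $W\in\Alg$. Then
\[
\DD(q,W):=\sum_{\gamma\ne1}W(\vt_\gamma^-,\vt_\gamma^+)\,\phi(\gamma)\,e^{-qd_\gamma},\qquad\sigma>1,
\]
extends holomorphically to $\Omega$. On $\Pi_\eps$ we have $\DD(q,W)\ll_\eps|q|^4\|W\|$, uniformly in $\phi$.
\end{proposition}

\begin{proof}
By integration against the measure $\tau$ in \eqref{boxes}, it is enough to treat $W(\xi,\eta)=F_1(\xi)F_2(\eta)$ with $F_1=\mathbf 1_I$ and $F_2=\mathbf 1_J$, uniformly in $I$ and $J$. We fix $Y\ge4$ and work in the region $|q|\le Y$, $\frac12<\sigma\le3$.

\medskip\noindent\emph{Step 1. The representation.}
Write $\phi(\gamma)=\langle\rho(\gamma)\mathbf e,\mathbf e\rangle$, with $\rho$ unitary and $\|\mathbf e\|=1$. Let $\pi$ be the representation of $G$ by right translation on the functions $f$ with $f(\gamma g)=\rho(\gamma)f(g)$ and $\|f(\cdot)\|\in L^2(\Gamma\backslash G)$. For $\Psi\in L^2(G)$ supported in a fixed compact set, put
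\[
P\Psi(g)=\sum_{\gamma\in\Gamma}\Psi(\gamma^{-1}g)\,\rho(\gamma)\mathbf e .
\]
The number of non-zero terms is bounded, so $\|P\Psi\|\ll\|\Psi\|_2$. The map $P$ commutes with right translations and sends $C_c^\infty(G)$ to smooth vectors.

Fix a smooth $b_0\ge0$ with integral $1$ and support in $[-\frac1{10},\frac1{10}]$, and let $b(u)=Yb_0(Yu)$. Then $\hat b(q):=\int b(u)e^{(q-1)u}du$ satisfies $|\hat b(q)|\ge\frac12$ for $|q|\le Y$. For a function $F$ on $\partial\HH$ define
\[
\Psi_F(g)=F(g\infty)\,b_0(x)\,b(u),\qquad g=k\,n_+(x)\,a_u,\quad k\in K,
\]
and take $v_1=\pi(\omega)P\Psi_{F_1}$ and $v_2=P\Psi_{F_2}$.

\medskip\noindent\emph{Step 2. Continuation of $L(q;v_1,v_2)$.}
Split the Fourier series of $F_j$ into dyadic blocks $F_{j,M}$, $M=1,2,4,\dots$, and write $v_j=\sum_Mv_{j,M}$ accordingly. The $n$-th Fourier coefficient of $F_j$ is $O(1/(1+|n|))$. Hence $\|F_{j,M}\|_2\ll M^{-1/2}$ and $\|F'_{j,M}\|_2\ll M^{1/2}$. Since $ga_t\infty=g\infty$ and $\mathrm{Ad}(\omega)X=-X$, the operator $X$ does not differentiate $F_{j,M}$. Therefore
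\[
\|v_{j,M}\|\ll YM^{-\frac12},\qquad\|Xv_{j,M}\|\ll Y^2M^{-\frac12},\qquad\|N_\pm v_{j,M}\|\ll Y^2M^{\frac12}.
\]
Lemma \ref{lem-laplace} with $M=M_1M_2$ gives $L(q;v_{1,M_1},v_{2,M_2})\ll_\eps Y^4(M_1M_2)^{-\eps}$ for $q\in\Pi_\eps$. This is summable over dyadic $M_1,M_2$. So $L(q;v_1,v_2)$ continues to the non-real points of our region, and is $O_\eps(Y^4)$ at those in $\Pi_\eps$.

\medskip\noindent\emph{Step 3. Comparison with $\DD(q,W)$.}
Unfolding gives
\[
\langle\pi(a_t)v_1,v_2\rangle=\sum_\gamma\phi(\gamma)\,c_\gamma(t),\qquad
c_\gamma(t)=\int_G\Psi_{F_2}(g)\,\Psi_{F_1}(\gamma^{-1}ga_t\omega)\,dg .
\]
Let $t\ge0$ and $d=d_\gamma$. Then $c_\gamma(t)=0$ unless $t=d+O(1)$. Thus any fixed finite set of $\gamma$ contributes to $L$ an entire function which is $O(Y^2)$ in our region, and we may assume that $d$ is large.

Write $\gamma=k_1a_d\,\omega k_2^{-1}$ with $k_1,k_2\in K$. Then $k_1\infty=\vt_\gamma^+$ and $k_2\infty=\vt_\gamma^-$. Put $g=k_1g'$. On the support of the integrand both $g'$ and $a_{-d}g'a_t$ are bounded. So the lower left entry of $g'$ is $O(e^{-d})$, and
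\[
g'=n_-(-e^{-d}x')\,n_+(x)\,a_u\qquad\text{with }x,x',u=O(1).
\]
With a suitable normalization, Haar measure is $e^{-d}dx\,dx'\,du$ in these coordinates. We find
\[
c_\gamma(t)=e^{-d}\iiint\Psi_{F_2}\big(k_1n_-(-e^{-d}x')\,n_+(x)\,a_u\big)\,
\Psi_{F_1}\big(k_2n_+(x')\,n_-(-e^{-d}x)\,a_{d-t-u}\big)\,dx\,dx'\,du .
\]
Now delete the two factors $n_-(\cdot)$. The smooth part of the integrand changes by $O(Y^3e^{-d})$. The values of $F_1$ and $F_2$ do not change, unless an endpoint of $I$ or $J$ is within $O(e^{-d})$ of $\vt_\gamma^-$ or $\vt_\gamma^+$. If $\nu$ is the sum of the unit masses at these four endpoints, we obtain
\[
c_\gamma(t)=e^{-d}\Big(W(\vt_\gamma^-,\vt_\gamma^+)\,(b*b)(d-t)+O\big(Y^3(e^{-d}+\nu[\gamma])\big)\Big),
\]
where the error vanishes unless $t=d+O(1)$. Hence
\[
\int_0^\infty e^{(1-q)t}c_\gamma(t)\,dt=\hat b(q)^2\,W(\vt_\gamma^-,\vt_\gamma^+)\,e^{-qd}+O\big(Y^3e^{-\sigma d}(e^{-d}+\nu[\gamma])\big).
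\]
The errors are entire in $q$, and $|\phi|\le1$. By Lemma \ref{lem-shadow}, the difference $L(q;v_1,v_2)-\hat b(q)^2\DD(q,W)$ extends holomorphically to $\sigma>\frac12$ and is $O(Y^3)$ in our region. Since $Y$ is arbitrary, Step 2 gives the continuation of $\DD(q,W)$. The choice $Y=\max(4,|q|)$ gives the bound.
\end{proof}

\section{From geodesic currents to the zeros of the zeta function}\label{sec-zeta}

\subsection{The weight of a closed geodesic}

For $z\in\HH\cup\partial\HH$, let $\Sep(z)$ be the set of geodesics which strictly separate $o$ from $z$. For regular points $z,z'\in\HH$, the number
\[
\delta(z,z'):=\mu\big(\Sep(z)\,\triangle\,\Sep(z')\big)=\|\mathbf 1_{\Sep(z)}-\mathbf 1_{\Sep(z')}\|^2_{L^2(\mu)}
\]
is the measure of the set of geodesics separating $z$ from $z'$. It is finite and $\Gamma$-invariant. The kernel $e^{-\|f-f'\|^2}$ is positive definite on any real Hilbert space. Therefore
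\[
\phi(\gamma):=e^{-\delta(o,\gamma o)}
\]
is a positive definite function on $\Gamma$.

Fix $R>2$. Let $\GG_R$ be the set of geodesics at distance at most $R$ from $o$, and let $\Gamma'$ be the set of hyperbolic elements with axis in $\GG_{R-1}$. Put
\[
m(\xi,\eta):=\mu\big(\GG_R\cap\Sep(\xi)\cap\Sep(\eta)\big).
\]
The boundary points which a given geodesic separates from $o$ form an arc, that is, at most two subintervals of $[0,2\pi)$. Hence
\begin{equation}\label{m-norm}
m\in\Alg,\qquad\|e^{2m}\|\le e^{8\mu(\GG_R)} .
\end{equation}
The distance $r$ from $o$ to the geodesic $(\xi,\eta)$ satisfies $1/\cosh r=|\sin\frac{\xi-\eta}2|$. We fix a smooth positive function $\kappa$ on $\partial\HH\times\partial\HH$ which equals this quantity when $r\le R$.

\begin{lemma}\label{lem-weight}
There is a measure $\nu_0$ on $\partial\HH$ of mass $2\mu(\GG_R)$ such that, for all $\gamma\in\Gamma'$,
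\begin{align}
\gamma_\pm&=\vt_\gamma^\pm+O(e^{-d_\gamma}),\label{w1}\\
\ell(\gamma)&=d_\gamma+2\log\kappa(\gamma_-,\gamma_+)+O(e^{-d_\gamma}),\label{w2}\\
i(\gamma,\mu)&=\delta(o,\gamma o)-2m(\gamma_-,\gamma_+)+O(\nu_0[\gamma]).\label{w3}
\end{align}
Moreover, $\Gamma'$ contains all but finitely many of the $\gamma$ for which $(\vt_\gamma^-,\vt_\gamma^+)\in\GG_{R-2}$.
\end{lemma}

\begin{proof}
The point $\gamma^{\pm1}o$ is within $2R$ of the ray $[o,\gamma_\pm)$, which gives \eqref{w1}. If the axis is at distance $r$ from $o$, then $\sinh(d_\gamma/2)=\cosh r\,\sinh(\ell(\gamma)/2)$, which gives \eqref{w2}. The last assertion follows from the same identity, together with the formula
\[
|\mathrm{tr}\,\gamma|=2\cosh(d_\gamma/2)\,\Big|\sin\frac{\vt_\gamma^+-\vt_\gamma^-}2\Big|,
\]
valid for every $\gamma\ne1$.

To prove \eqref{w3}, remove from $\mu$ its possible atom at the axis of $\gamma$. This changes none of the three main terms, and the measure remains $\gamma$-invariant. All but countably many points of the axis are now regular. Choose such a point $p$ with $d(o,p)\le R$, so that $\Sep(p)\subset\GG_R$ and $i(\gamma,\mu)=\delta(p,\gamma p)$. For regular $z$,
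\[
\delta(o,z)-\delta(p,z)=2\mu\big(\Sep(p)\cap\Sep(z)\big)-\mu(\Sep(p)).
\]
We add these identities for $z=\gamma o$ and $z=\gamma^{-1}p$. Since $\delta(o,\gamma^{-1}p)=\delta(p,\gamma o)$, we get
\begin{equation}\label{exact}
\delta(o,\gamma o)-i(\gamma,\mu)=2\Big(\mu\big(\Sep(p)\cap\Sep(\gamma o)\big)+\mu\big(\Sep(p)\cap\Sep(\gamma^{-1}p)\big)-\mu(\Sep(p))\Big).
\end{equation}
Half-planes are convex, so
\[
\Sep(\gamma_-)\cap\Sep(\gamma_+)\subset\Sep(p)\subset\Sep(\gamma_-)\cup\Sep(\gamma_+).
\]
If we replace $\gamma o$ by $\gamma_+$ and $\gamma^{-1}p$ by $\gamma_-$, the right hand side of \eqref{exact} therefore becomes $2m(\gamma_-,\gamma_+)$.

It remains to bound the effect of this replacement. In the disc model centred at $o$, both points move by $O(e^{-d_\gamma})$. A geodesic is affected only if it passes within $O(e^{-d_\gamma})$ of $\gamma_+$ or $\gamma_-$. If it belongs to $\GG_R$, it then has an endpoint within $O(e^{-d_\gamma})$ of that point. So we may take for $\nu_0$ the measure which counts the endpoints of $\mu|_{\GG_R}$.
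\end{proof}

\subsection{Proof of Theorem A(i)}

Let $\gamma_0$ be the primitive element of which $\gamma$ is a positive power, and put
\[
E(q):=\sum_{\{\gamma\}}\ell(\gamma_0)\,e^{-q\ell(\gamma)-i(\gamma,\mu)},\qquad\sigma>1,
\]
where the sum is over all hyperbolic classes. Since $i(\gamma_0^n,\mu)=n\,i(\gamma_0,\mu)$, we have $Z_\mu'/Z_\mu(q)=\sum_{k\ge0}E(q+k)$. The sum over $k\ge1$ converges absolutely for $\sigma>0$. As $\Omega$ is simply connected, it is enough to continue $E$ holomorphically to $\Omega$.

\medskip\noindent\emph{Step 1. From conjugacy classes to group elements.}
Fix $h\in C_c^\infty(-1,1)$ with $h\ge0$ and $\sum_{n\in\Z}h(u-n)=1$. For each cusp of $\Gamma\backslash\HH$, use a coordinate $x+iy$ in which the cusp is $\infty$ and its stabilizer is generated by $z\mapsto z+1$. The horoball $\{y>1\}$ is disjoint from its other images. For $k\ge1$, let $\chi_k$ be the $\Gamma$-invariant function which equals $h(\log y-k)$ on these horoballs and vanishes outside their images. Then $\chi_0=1-\sum_{k\ge1}\chi_k$ has compact support modulo $\Gamma$, and $E=\sum_{k\ge0}E_k$ with
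\[
E_k(q):=\sum_{\{\gamma\}}\Big(\int_{\gamma_0}\chi_k\Big)\,e^{-q\ell(\gamma)-i(\gamma,\mu)} .
\]
Here the integral is with respect to arc length, over one primitive period of the axis.

We claim that there are $R$ and functions $A_k\in\Alg$, supported on the pairs of endpoints of geodesics in $\GG_{R-2}$, such that $\sup_k\|A_k\|<\infty$ and
\begin{equation}\label{unfold}
E_k(q)=\sum_{\gamma\in\Gamma'}A_k(\gamma_-,\gamma_+)\,e^{-q\ell(\gamma)-i(\gamma,\mu)} .
\end{equation}
For $k=0$, write $\chi_0=\sum_{\alpha\in\Gamma}\chi\circ\alpha$ with $\chi\in C_c^\infty(\HH)$, and let $A_0(\xi,\eta)$ be the integral of $\chi$ over the geodesic $(\xi,\eta)$. This is a smooth function. The conjugates of $\gamma$ are indexed by $\Gamma/\langle\gamma_0\rangle$, so \eqref{unfold} follows by unfolding.

For $k\ge1$, let $A_k$ be the sum over the cusps of the functions which, in the cusp coordinate, are given by
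\[
h(\xi)\,\Lambda\big(e^{-k}(\eta-\xi)\big),\qquad\Lambda(r):=\int_\R h\Big(\log\frac{|r|}{2\cosh u}\Big)\,du .
\]
The second factor is the integral of $h(\log y-k)$ over $(\xi,\eta)$, and the first factor sums to $1$ over integer translates. So \eqref{unfold} again follows by unfolding. The function $\Lambda$ is smooth and vanishes for $|r|\le2/e$. For large $|r|$ it equals $2\int h(\log y)(1-4y^2/r^2)^{-1/2}dy/y$, which is smooth in $1/r$. Hence $\Lambda'$ and $\Lambda''$ are bounded and integrable, and \eqref{smooth-norm} bounds $\|A_k\|$ uniformly. On the support we have $|\xi|\le1$ and $|\eta-\xi|\ge2$, so the geodesic meets a fixed compact set. This proves the claim.

\medskip\noindent\emph{Step 2. Continuation of $E_k$.}
Let $\frac12<\sigma\le3$ and put
\[
W_{k,q}:=A_k\,\kappa^{-2q}\,e^{2m}.
\]
This is an entire function of $q$ with values in $\Alg$. By \eqref{smooth-norm} and \eqref{m-norm}, $\|W_{k,q}\|\ll|q|^2$. By \eqref{w2} and \eqref{w3}, the general term of \eqref{unfold} equals
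\[
W_{k,q}(\gamma_-,\gamma_+)\,\phi(\gamma)\,e^{-qd_\gamma}+O\Big(e^{-\sigma d_\gamma}\big(|q|e^{-d_\gamma}+\nu_0[\gamma]\big)\Big).
\]
By \eqref{osc} and \eqref{w1}, we may replace $\gamma_\pm$ by $\vt_\gamma^\pm$ at the cost $O(e^{-\sigma d_\gamma}\nu_{W_{k,q}}[\gamma])$. We may then extend the sum from $\Gamma'$ to all $\gamma\ne1$, which adds a bounded number of non-zero terms by Lemma \ref{lem-weight}.

Each error term is entire in $q$. By Lemma \ref{lem-shadow}, their absolute values have sum $O(|q|^2)$. By Vitali's theorem, $E_k(q)-\DD(q,W_{k,q})$ extends holomorphically to $\sigma>\frac12$, with the same bound. Proposition \ref{prop-sector} now shows that $E_k$ extends holomorphically to $\Omega$, and that
\begin{equation}\label{Ek-bound}
E_k(q)\ll_\eps|q|^6\qquad\text{on }\Pi_\eps .
\end{equation}
This bound is uniform in $k$. It is also uniform when $\mu$ is replaced by $t\mu$ with $0\le t\le1$.

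\medskip\noindent\emph{Step 3. Summation over $k$.}
By \eqref{Ek-bound} and absolute convergence for $\sigma>1$, the functions $E_k$ are uniformly bounded on compact subsets of $\Omega$. A closed geodesic which meets the support of $\chi_k$ has primitive length at least $2(k-1)$. Hence $E_k(q)\ll e^{-k}$ for $\sigma\ge2$. By the two-constants theorem, for each compact subset of $\Omega$ there is $c>0$ such that $E_k\ll e^{-ck}$ on it. So $\sum_kE_k$ converges locally uniformly on $\Omega$. \qed

\section{Closed surfaces and the prime geodesic theorem}\label{sec-closed}

In this section $\Gamma\backslash\HH$ is a closed surface. Then $E=E_0$, and $i(\gamma,\mu)\ll\ell(\gamma)$ by compactness. We put
\[
\mathcal Z(q,t):=\prod_{\{\gamma\}\ \mathrm{primitive}}\big(1-e^{-q\ell(\gamma)-t\,i(\gamma,\mu)}\big).
\]

\subsection{Continuation across the real axis}

We use two known results.

\begin{theorem}[\cite{BS}; see also \cite{Po,Mo}]\label{thm-bs}
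There are a partition of $\partial\HH$ into finitely many arcs $I_j$ and elements $g_j\in\Gamma$ with the following properties. The map $T$ which equals $g_j$ on $I_j$ is Markov, and an iterate of $T$ is uniformly expanding. Apart from finitely many exceptions, the primitive periodic orbits of $T$ correspond bijectively to the primitive classes $\{\gamma\}$. The orbit of a point $\xi$ of period $n$ corresponds to $\{\gamma\}$ if the branch of $T^n$ at $\xi$ is $\gamma^{-1}$, and then $\xi=\gamma_+$.
\end{theorem}

\begin{theorem}[\cite{BK}; \cite{Ru} for weights which are not piecewise continuous]\label{thm-bk}
Let $T$ be a piecewise monotone map of an interval with a generating partition, and let $\psi$ be a complex function of bounded variation. Put $\psi_n=\prod_{k<n}\psi\circ T^k$ and $\Theta=\lim_n(\sup|\psi_n|)^{1/n}$. Then
\[
\exp\Big(-\sum_{n\ge1}\frac{z^n}n\sum_{T^n\xi=\xi}\psi_n(\xi)\Big)
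\]
extends holomorphically to $|z|<1/\Theta$.
\end{theorem}

\begin{proposition}\label{prop-cont}
The function $\mathcal Z(q,1)$ extends holomorphically to $\sigma>0$. For some $t_0>0$, the function $\mathcal Z(q,t)$ extends holomorphically to $\{\sigma>\frac14,\ |t|<t_0\}$.
\end{proposition}

\begin{proof}
A geodesic cuts $\partial\HH$ into two arcs. We take both half-open in the counterclockwise sense, so that every boundary point lies on a definite side. For $\xi\in\partial\HH$ and regular $z,z'$, put
\[
\beta_\xi(z,z')=\int\big(\mathbf 1[g\text{ separates }z\text{ from }\xi]-\mathbf 1[g\text{ separates }z'\text{ from }\xi]\big)\,d\mu(g).
\]
This is a $\Gamma$-invariant additive cocycle in $(z,z')$. As a function of $\xi$ it has total variation at most $4\delta(z,z')$. If we remove the axis of $\gamma$ and choose a regular point $p$ on it, as in Lemma \ref{lem-weight}, we get
\begin{equation}\label{period}
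\beta_{\gamma_+}(o,\gamma o)=\beta_{\gamma_+}(p,\gamma p)=i(\gamma,\mu).
\end{equation}

For $\xi\in I_j$ let $\psi(\xi)=|T'(\xi)|^{-q}\exp(-t\beta_\xi(o,g_j^{-1}o))$. This function has bounded variation. If $\gamma_n^{-1}$ is the branch of $T^n$ at $\xi$, then
\[
\psi_n(\xi)=|(T^n)'(\xi)|^{-q}\exp\big(-t\beta_\xi(o,\gamma_no)\big).
\]
Clearly $\beta_\xi(o,\gamma_no)=O(n)$. It is also bounded below, uniformly in $n$ and $\xi$. Indeed, the sequence $\gamma_no$ has bounded steps, and by expansion its Busemann function based at $\xi$ decreases at a uniform linear rate. It is therefore a quasi-geodesic, and stays at bounded distance from $[o,\xi)$. A geodesic which contributes negatively separates $\gamma_no$ from this ray, so it passes at bounded distance from $\gamma_no$.

It follows that $\Theta<1$, locally uniformly in the parameters, both for $t=1$, $\sigma>0$ and for small $|t|$, $\sigma>\frac14$. The function in Theorem \ref{thm-bk} is jointly holomorphic in $z$ and the parameters near $z=0$. By Hartogs' theorem it remains so near $|z|\le1$. By \eqref{period} and Theorem \ref{thm-bs}, for large $\sigma$ its value at $z=1$ is $\mathcal Z(q,t)$, up to finitely many Euler factors. These factors do not vanish in either region, if $t_0$ is small.
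\end{proof}

The factors of $Z_\mu$ with $k\ge1$ converge for $\sigma>0$ to a function without zeros. So Proposition \ref{prop-cont} and Theorem A(i) prove Theorem A(ii).

\subsection{Proof of Theorem B}

Let $S(t)$ be the left hand side of \eqref{B1} with $i(\gamma,\mu)$ replaced by $t\,i(\gamma,\mu)$. For $t\ge0$, the non-primitive classes would add $O(x^{1/2})$ to this sum. Mellin inversion therefore gives
\[
S(t)=\frac1{2\pi i}\int_{\sigma=2}\MMM[\Phi](q)\,x^q\,\frac{\partial_q\mathcal Z}{\mathcal Z}(q,t)\,dq+O(x^{\frac12}).
\]
We may assume that $\eps$ is so small that $\mathcal Z(\cdot,0)$ and $\mathcal Z(\cdot,1)$ have no zeros in $(\frac12,\frac12+\eps]$. The logarithmic derivative in the integrand is the series $E$ for the current $t\mu$. Since $\MMM[\Phi]$ decays rapidly, \eqref{Ek-bound} allows us to move the contour to $\sigma=\frac12+\eps$. For $t=1$ this proves \eqref{B1}.

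Now let $S_0(t)$ be the integral of the same expression over the boundary of the rectangle $\frac12+\eps\le\sigma\le2$, $|\Im(q)|\le1$. Decrease $t_0$ so that $\mathcal Z$ is holomorphic and non-zero near this boundary for $|t|\le t_0$. Then $S-S_0$ is holomorphic in $|t|\le t_0$, and is $O(x^{C_1})$ there for some constant $C_1$. On the segment $[0,t_0]$ it is $O(x^{\frac12+\eps})$, by the same contour shift and the uniformity of \eqref{Ek-bound}.

In the disc slit along $[0,t_0]$, the harmonic measure of the slit seen from $t$ tends to $1$ as $t\to0$. By the two-constants theorem, $S-S_0=O(x^{\frac12+2\eps})$ on a smaller disc which does not depend on $x$. Cauchy's estimate gives the same bound for $S^{(k)}(0)-S_0^{(k)}(0)$.

The left hand side of \eqref{B2} is $(-1)^kS^{(k)}(0)$. The number $S_0^{(k)}(0)$ is a sum of residues at the zeros of $\mathcal Z(\cdot,0)$ in the rectangle. By Selberg's theorem these zeros are the $s_j$, and each residue is $x^{s_j}$ times a polynomial in $\log x$. \qed

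\section{From generalized period functions to resonant states}\label{sec-farey}

Let $\sigma>0$, $0<|w|<1$ and $\lambda=q(1-q)$. By \cite[Theorems 1.3 and 1.4]{BI2}, the even generalized period functions attached to $(q,w)$ are the holomorphic functions on $\Re(z)>0$ which are bounded on $(0,1]$ and satisfy
\begin{equation}\label{three}
f(z)=z^{-2q}f(1/z),\qquad f(z)=w\Big(f(z+1)+(z+1)^{-2q}f\Big(\frac z{z+1}\Big)\Big).
\end{equation}
Such a function has the form $f(z)=\int_0^\infty e^{-zt}t^{2q-1}\varphi(t)\,dt$. The function $u_w(iy)$ of \cite[Section 3.1]{BI2} is the limit as $x\to0^+$ of
\begin{equation}\label{hankel}
\int_0^\infty\sqrt{ty}\,J_{q-\frac12}(ty)\,e^{-xt}\,t^{q-1}\varphi(t)\,dt .
\end{equation}
In \cite{BI2} the parameter $x$ serves to make the integral converge. We read it as the real coordinate on the quadrant $Q=\{x>0,\ y>0\}$.

\subsection{Eigenfunctions on a quadrant}

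For $f$ holomorphic on $\Re(z)>0$, the function
\[
D_f(x+iy):=y^q\int_{-1}^1(1-r^2)^{q-1}f(x+iry)\,dr\ \Big/\int_{-1}^1(1-r^2)^{q-1}dr
\]
satisfies $\Delta D_f=\lambda D_f$ on $Q$, as one checks by an integration by parts. This is the transverse Poisson transform of \cite{BLZ}. By Poisson's integral for the Bessel function, \eqref{hankel} is $\doteq D_f(x+iy)$.

The function $y^{-q}D_f$ is real-analytic up to the positive real axis, where it equals $f$. We call $f$ the boundary function. An eigenfunction $D=y^q\sum_nF_n(x)y^n$ on $Q$ with this regularity is determined by its boundary function $F_0$, because $F_1=0$ and $n(n+2q-1)F_n=-F_{n-2}''$.

Let $\iota(z)=-1/(z+1)$ be the rotation of order three of $\TT$. For a function $D$ on $Q$, continuous up to the imaginary axis, put
\[
\widetilde D(x+iy)=D(|x|+iy),\qquad D^*=\widetilde D\circ\iota+\widetilde D\circ\iota^2,\qquad U_D=\frac w{1+w}\big(\widetilde D+D^*\big).
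\]
On $Q$ and near the imaginary axis,
\[
D^*(z)=D\Big(\frac1{\bar z+1}\Big)+D\Big(1+\frac1{\bar z}\Big),
\]
and both arguments lie in $Q$. Comparing boundary functions, we see that \eqref{three} is equivalent to the following identities for $D=D_f$:
\begin{equation}\label{three-D}
D(1/\bar z)=D(z),\qquad D=wD^*\qquad\text{on }Q .
\end{equation}

We shall also use the Green function (see \cite{Iw})
\[
G_q(z,z')\doteq r^q\,{}_2F_1(q,q;2q;r),\qquad r=\frac{4yy'}{|z-\bar z'|^2}.
\]
If $V$ is outgoing, then $G_q(z,\cdot)\nabla V-V\nabla G_q(z,\cdot)$ has hyperbolic norm $O(\varrho^{2\sigma+1})$ near infinity. Large circles about $i$ have length $O(\varrho^{-1})$. So Green's formula for $V$ has no term at infinity. In particular, an outgoing solution of $\Delta V=\lambda V$ on all of $\HH$ is zero. Note also that isometries preserve the class of outgoing functions.

\subsection{Proof of Theorem C}

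Let $f$ be an even generalized period function and $D=D_f$. We iterate \eqref{three} for real $z$, using $|w|<1$ and the boundedness of $f$ near $0$. By analytic continuation,
\[
f(z)=\sum_{n\ge0}\frac{w^{n+1}}{(nz+1)^{2q}}\,f\Big(1+\frac z{nz+1}\Big),\qquad\Re(z)>0 .
\]
For $|z|<2$ the derivative of the $n$-th term is $O((n+1)|w|^n)$. Hence $f$ is Lipschitz there, and so is $y^{-q}D$. By the first identity in \eqref{three-D}, $\widetilde D$ is outgoing and $U_D$ is symmetric and outgoing.

By the second identity, $D$ is analytic across the imaginary axis and $U_D=D$ on $Q$. In particular $U_D(iy)\doteq u_w(iy)$. Off the sides of $\TT$ we have $\Delta U_D=\lambda U_D$. On the imaginary axis, the derivative from inside $\TT$ is
\[
\partial_xU_D=\frac w{1+w}\Big(-1+\frac1w\Big)\partial_xD=\frac{1-w}{1+w}\,\partial_xD .
\]
So $a\,\partial_xU_D$ is continuous across this side. The other two sides follow by symmetry, and $U_D$ solves \eqref{transm}.

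Conversely, let $U$ be a symmetric outgoing solution of \eqref{transm}, and put $D=U|_Q$. Then $|y\,\partial_xD|\ll\varrho^\sigma$. Integrating by parts over $\{x>x_0\}$ and letting $x_0\to0$, we find a function $h(y)=O(\varrho(iy)^\sigma)$ such that
\[
\int_Q\big(\nabla D\cdot\nabla\psi-\lambda y^{-2}D\psi\big)\,dx\,dy=\int_0^\infty h(y)\,\psi(iy)\,\frac{dy}y
\]
for all $\psi\in C_c^\infty(\HH)$. Call this distribution $\mathbf h$. Then $(\Delta-\lambda)\widetilde D=2\mathbf h$. Near the imaginary axis, \eqref{transm} gives
\[
(\Delta-\lambda)U=\Big(1-\frac{1-w}{1+w}\Big)\mathbf h=\frac{2w}{1+w}\,\mathbf h .
\]
By symmetry, $U-U_D$ is an outgoing eigenfunction on all of $\HH$, so it vanishes. On $Q$ this says that $D=wD^*$, and \eqref{three-D} holds.

Finally, Green's formula gives $D(z)=2\int_0^\infty G_q(z,iv)\,h(v)\,dv/v$. Hence $y^{-q}D$ is real-analytic up to the positive real axis, with boundary function
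\[
f(x)\doteq\int_0^\infty\Big(\frac v{x^2+v^2}\Big)^qh(v)\,\frac{dv}v .
\]
This function is holomorphic for $\Re(x)>0$, so $D=D_f$. It satisfies \eqref{three} because $D$ satisfies \eqref{three-D}, and it is bounded on $(0,1]$ because $U$ is outgoing. Thus $f$ is an even generalized period function and $U(iy)\doteq u_w(iy)$. \qed

\end{document}
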